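\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\st}{{*}}
\title{Simple symmetric Venn diagrams with any prime number of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a simple, rotationally symmetric Venn diagram with $n$ curves for every prime $n$. The largest cases
known before, $n=17$, $19$ and $23$, are due to Dzoba (2026), whose proof consists of machine-checked certificates
with up to $8{,}388{,}606$ faces. The proof here is short and uses no computation. One sector of the dual map starts
as a $2\times(n-2)$ grid and grows by a single local move, which pushes a strip of squares across a box in the
hypercube. A one-line recurrence on the block lengths of a binary word decides where the move is applied, so that
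every necklace is produced exactly once. The resulting diagrams are monotone.
\end{abstract}

\section{Statement}
A family of $n$ Jordan curves in the plane, meeting in finitely many points, is an \emph{$n$-Venn diagram} if each of
the $2^n$ ways of choosing the inside or the outside of every curve defines a nonempty connected region. The diagram
is \emph{simple} when at most two curves pass through any point, and \emph{symmetric} when some rotation through
$2\pi/n$ permutes the curves. Symmetry forces $n$ to be prime \cite{Hen63,WW08}. Griggs, Killian and Savage
\cite{GKS04} showed that every prime occurs, by a construction that is far from simple, and Killian, Ruskey, Savage
and Weston \cite{KRSW04} raised its number of crossings to about half of the $2^n-2$ that a simple diagram has.
Simple symmetric diagrams have been found one size at a time: with five curves by Gr\"unbaum \cite{Gru75}, with seven
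by Gr\"unbaum and by Edwards \cite{Gru92,Edw98}, with 11 and 13 by Mamakani and Ruskey \cite{MR12,MR14}, and with 17,
19 and 23 by Dzoba \cite{Dzo26}. From 11 curves onwards they come from computer searches. Whether they exist for all
primes is the problem discussed in \cite{RSW06}; it is listed as open in \cite{BGMV25}, and we know of no earlier
solution.

\begin{theorem}\label{thm:main}
For every prime $n$ there is a simple symmetric Venn diagram with $n$ curves. In particular there are such diagrams
with 17, with 19 and with 23 curves.
\end{theorem}

Circles settle $n=2$ and $n=3$, so from now on $n\ge5$ is prime. Section~\ref{sec:encoding} reduces the theorem to
building a disk of squares that carries one word from each necklace. Section~\ref{sec:method} gives the starting disk
and the move, Section~\ref{sec:representatives} chooses the words, and Section~\ref{sec:n} shows that the move
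produces exactly those words. Apart from elementary plane topology, the proof quotes no results.

Several ingredients come from earlier work. Drawing the dual inside the hypercube, one sector at a time, is the
standard approach, and choosing necklace representatives by their block codes is the idea of \cite{GKS04}. The
shortest case of our move is the lens insertion of \cite{Dzo26}. The longer cases create regions in matching pairs on
the two sides of a curve, as in Venn's inductive construction \cite{Ven80} and in the crosscut symmetry of
\cite{MR12}. What we add is the starting sector, the rule for choosing representatives, and the way the two fit the
move.

\section{Encoding}\label{sec:encoding}
Words are binary. A \emph{necklace} is the set of cyclic rotations of a nonconstant word of length $n$; it has $n$
members because $n$ is prime. Let
\[
\tau(x_1\dots x_n)=x_{n-1}x_nx_1\dots x_{n-2}
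\]
be the rotation by \emph{two} places. Since $n$ is odd, the powers of $\tau$ are all the rotations.

A star in a word marks a free coordinate, so a word of length $n$ with one star is an edge of the $n$-cube, and one
with two stars is a square. Consider a closed disk cut into quadrilaterals, with its vertices labelled by words of
length $n$ so that the labels round each face run round a square of the cube. An edge whose labels differ in
coordinate $i$ is an \emph{$i$-edge}. In each face, join the midpoints of opposite edges by two segments that cross at
the centre. A segment joining two $i$-edges is an \emph{$i$-segment}. We call the disk a \emph{sector} if
\begin{enumerate}
\item[(S1)] its boundary consists of two paths $P$ and $P'$ from $0^n$ to $1^n$, whose $j$th vertices are labelled
$1^j0^{n-j}$ and $\tau(1^j0^{n-j})$ respectively, for $0\le j\le n$; and
\item[(S2)] for each $i$, the $i$-segments form a single arc, from the $i$-edge of $P$ to the $i$-edge of $P'$.
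\end{enumerate}
The \emph{inventory} of a sector is the list, with multiplicity, of the labels of the vertices not on $P'$.

\begin{proposition}\label{prop:sector}
If the inventory of some sector consists of exactly one word from each necklace, then a simple symmetric $n$-Venn
diagram exists.
\end{proposition}

\begin{proof}
Map the sector homeomorphically onto a lune of angle $2\pi/n$ on the round sphere, with $0^n$ and $1^n$ at the poles,
so that the rotation $R$ through $2\pi/n$ takes the vertices and edge midpoints of $P$ to those of $P'$. For
$0\le k<n$ take the image under $R^k$ and apply $\tau^k$ to its labels. By (S1) the labels agree along common
meridians, so the copies form a labelled quadrangulation of the sphere. By hypothesis every word of length $n$ labels
exactly one vertex.

By (S2), the $i$-segments form one arc across each lune. Each bounding meridian has just one $i$-edge, so these $n$
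arcs join into a Jordan curve $C_i$. Curves meet only at centres of faces, where exactly two of them cross, and $R$
takes $C_i$ to $C_{i+2}$ (indices modulo $n$). The complement of the curves has one component for each vertex, made
of the quarter-faces at that vertex. A path of edges crosses $C_i$ exactly when the $i$th coordinate of its label
changes, so $C_i$ separates the vertex $x$ from $0^n$ if and only if $x_i=1$. Stereographic projection from $0^n$
gives the diagram.
\end{proof}

\section{Method}\label{sec:method}
For a word $p$ of length at most $n-2$, possibly empty, put
\[
K(p)=\{\,p\,1^a0^b:\ a,b\ge1,\ |p|+a+b=n\,\}.
\]

\paragraph{Ladders.} Let $u$ be a word of length $t\le n-2$ with exactly one star, and write $u[0]$ and $u[1]$ for the
words obtained by filling in the star. The \emph{ladder} $L(u)$ is the strip formed by the squares
\[
u\,1^j\,\st\,0^{\,n-t-j-1},\qquad j=0,1,\dots,n-t-2,
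\]
each glued to the next along their common edge. The last coordinate is $0$ throughout. If $t\le n-3$, then $L(u)$
consists of the square $u\,\st\,0^{n-t-1}$ followed by the ladder $L(u1)$.

\paragraph{The starting sector.} Take the product of the path $11,\,10,\,00$ in the first two coordinates with the
path $1^j0^{n-2-j}$, $0\le j\le n-2$, in the others. This is a $2\times(n-2)$ grid of squares. From the corner $0^n$
to the corner $1^n$, one half of its boundary changes the coordinates in the order $1,2,\dots,n$, and the other in the
order $3,\dots,n,1,2$. This is (S1). For each $i$ the $i$-segments run straight across the grid from $P$ to $P'$,
which is (S2). The vertices not on $P'$ are the words $11\,1^j0^{n-2-j}$ and $10\,1^j0^{n-2-j}$ with $0\le j\le n-3$.
Thus the inventory is
\[
K(\varnothing)\cup K(10),
\]
where $\varnothing$ is the empty word. The grid contains the ladder $L(1\st)$.

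\paragraph{The move.} All further vertices are supplied by the following operation, which we call \emph{pushing} a
ladder.

\begin{lemma}\label{lem:push}
Suppose that a sector contains a ladder $L(u)$ with $|u|\le n-3$. Then $L(u)$ can be replaced by a disk with the same
boundary so that the result is a sector, the inventory gains exactly the words of $K(u[0]0)\cup K(u[1]0)$, and the new
disk contains the three face-disjoint ladders $L(u[0]\st)$, $L(u[1]\st)$ and $L(u0)$.
\end{lemma}

\begin{proof}
Put $m=n-|u|-1\ge2$. Form the three-dimensional box that is the product of the square $u\st$, in the first $|u|+1$
coordinates, with the path $1^j0^{m-j}$, $0\le j\le m-1$, in the last $m$. Its surface has six sides:
\begin{center}
\begin{tabular}{ll}
\toprule
bottom and top & $u\,\st\,0^m$ \quad and \quad $u\,\st\,1^{m-1}0$\\
front and back & $L(u1)$ \quad and \quad $L(u0)$\\
left and right & $L(u[0]\st)$ \quad and \quad $L(u[1]\st)$\\
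\bottomrule
\end{tabular}
\end{center}
The bottom and the front together are $L(u)$. Replace them by the other four sides, which form a disk with the same
boundary. No vertex is lost, since every vertex of $L(u)$ is on that boundary. The new vertices are
$u[\varepsilon]\,0\,1^j0^{m-j}$ with $\varepsilon\in\{0,1\}$ and $1\le j\le m-1$, as claimed.

Condition (S1) is unaffected. For each coordinate $i$ that varies on the box, the $i$-segments on its surface form one
loop round the box, and this loop meets $L(u)$ in one arc. The replacement exchanges that arc for the rest of the
loop, so (S2) is preserved.
\end{proof}

\section{Representatives}\label{sec:representatives}
A word that begins with $1$ and ends with $0$ splits uniquely into \emph{blocks} $1^a0^b$ with $a,b\ge1$. The list of
their lengths is its \emph{block code} \cite{GKS04}. By a \emph{code} we mean a sequence $(c_1,\dots,c_k)$ of integers
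$c_i\ge2$ with sum $n$. Its $k$ rotations are distinct, because the number of repetitions of a period would be a
divisor of $n$ smaller than $n$. So if we pick one code from each rotation class of codes, the words with the picked
block codes comprise exactly one word from each necklace.

It would be natural to put a longest block last. However, pushing $L(r\st)$ creates $K(r00)$ and $K(r10)$ together,
and when $r$ ends in $0$ their codes have the forms $(\dots,c+2,\ell)$ and $(\dots,c,2,\ell)$. We therefore measure
blocks in a way that treats these two codes alike.

\paragraph{Scores.} A \emph{scoring} of a code is a sequence of integers $s_1,\dots,s_k$ with
\begin{equation}\label{eq:score}
s_i=c_i+\max(0,\,4-s_{i+1})\qquad\text{(indices modulo $k$).}
\end{equation}
We say that part $i+1$ hands the \emph{bonus} $\max(0,4-s_{i+1})$ to part $i$.

\begin{lemma}\label{lem:score}
\textup{(a)} Every scoring has an entry at least $5$, and no code has two scorings.

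\textup{(b)} A code with no scoring has a rotation $(\alpha,3,2,2)$ in which $\alpha$ is a concatenation, possibly
empty, of single parts $3$ and pairs $2,2$.
\end{lemma}

\begin{proof}
(a) If all $s_i\le4$, summing \eqref{eq:score} gives $2\sum s_i=n+4k$, although $n$ is odd. Two scorings $s,s'$ satisfy
$|s_i-s'_i|\le|s_{i+1}-s'_{i+1}|$ for all $i$, so equality holds all round the cycle. Where $s_{i+1}\ge5$, equality is
possible only if both sides vanish. Hence $s=s'$.

(b) Choose $j$, give part $j$ the provisional score $4$, and use \eqref{eq:score} to compute $s_{j-1},s_{j-2},\dots$
round the cycle, ending with a new value of $s_j$. If this value is at least $4$, it hands on the same bonus $0$ as
the provisional one, and we have a scoring. This succeeds whenever $c_j\ge4$, so a code with no scoring has only parts
$2$ and $3$. Both occur, as $n\ge5$ is prime.

The procedure also succeeds if $c_j=3$ is followed, cyclically, by a maximal run of $2$s of odd length. Indeed, the
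part after the run has score at least $3$, so the scores in the run, read backwards, are $2,4,2,\dots,2$ or
$3,3,\dots,3$, and part $j$ receives a positive bonus. So in a code with no scoring all maximal runs of $2$s have even
length. Rotate it to end with the first two parts of one such run.
\end{proof}

\paragraph{Leading codes.} In a code with a scoring, a part of maximum score is a \emph{peak}. The \emph{gap} of a
peak $i$ is $c_i+\dots+c_{j-1}$, where $j$ is the next peak in cyclic order; a lone peak has gap $n$. The code is
\emph{leading} if its last part is a peak and the cyclic sequence of gaps, read starting from this peak, is
lexicographically greatest among its rotations. The sequence of gaps is itself a code, so its rotations are distinct.
Therefore \emph{every code with a scoring has exactly one leading rotation}.

\begin{lemma}\label{lem:leading}
The following hold for codes, where $\alpha$ may be empty.
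\begin{enumerate}
\item[\textup{(a)}] $(n)$ and $(2,n-2)$ are leading.
\item[\textup{(b)}] For $c\ge2$, the code $(\alpha,c,2,\ell)$ is leading if and only if $(\alpha,c+2,\ell)$ is.
\item[\textup{(c)}] If $(\alpha,c,\ell)$ is leading and $c\ge3$, then $(\alpha,c-1,\ell+1)$ is leading.
\item[\textup{(d)}] If $\alpha$ is a concatenation of single parts $3$ and pairs $2,2$, then $(\alpha,3,4)$ is leading.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The scorings are $(n)$ and $(2,n)$.

(b) A leading code has last score at least $5$. When the last score is at least $5$, the displayed part $2$ of the
first code has score $2$ and is not a peak. The part $c$ before it then has score $c+2$, as does the part $c+2$ of the
second code. All other equations \eqref{eq:score} are the same for the two codes. So such scorings correspond, with
the same peaks and gaps.

(c) Let $s_1,\dots,s_k$ be the scoring of the old code, and $M=s_k\ge5$ its maximum. For the new code put
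$s'_{k-1}=c-1=s_{k-1}-1$, and compute $s'_{k-2},\dots,s'_1$ and finally $s'_k$ from \eqref{eq:score}. Changing a score
by at most $1$ changes the bonus it hands on by at most $1$. Hence $|s'_i-s_i|\le1$ for all $i<k$, and $s'_k\ge M$
because the last part has grown by $1$. In particular part $k$ still hands on the bonus $0$, so $s'$ is a scoring.
Moreover,
\begin{equation}\label{eq:cut}
\text{if $j<k$ and $\max(s_j,s'_j)\ge5$, then $s'_i=s_i$ for all $i<j$, and $s'_k=M+1$,}
\end{equation}
since part $j$ then hands on the bonus $0$ in both scorings.

If $s'_j\le4$ for all $j<k$, then $k$ is the only new peak and we are done. Otherwise $s'_k=M+1$ by \eqref{eq:cut},
and this is the new maximum. Suppose that $i<k$ is another new peak. Then $s_i=M$ and $s'_i\ne s_i$, so $i$ is an old
peak, and by \eqref{eq:cut} it is the last old peak before $k$. Thus $i$ and $k$ are the only new peaks. The gap of
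$i$ has decreased by $1$ and the gap of $k$ has increased. The old gap of $k$ was at least that of $i$, so the new gap
of $k$ is strictly the larger.

(d) The code has a scoring by Lemma~\ref{lem:score}(b), and its last part hands on the bonus $0$. Read the other parts
from right to left. A part $3$ that receives a bonus $b\in\{0,1\}$ has score $3+b$ and hands on $1-b$. A pair $2,2$
that receives $b\in\{0,1\}$ has scores $4-b,\,2+b$ and hands on $b$. So all scores but the last are at most $4$, and by
Lemma~\ref{lem:score}(a) the last part is the only peak.
\end{proof}

\section{\texorpdfstring{$n$}{n} curves}\label{sec:n}
We now prove Theorem~\ref{thm:main}. From each rotation class of codes with a scoring, pick the leading code. From
each remaining class, pick one code $(\alpha,3,2,2)$ as in Lemma~\ref{lem:score}(b), and call it \emph{exceptional}.
By Proposition~\ref{prop:sector} it suffices to build a sector whose inventory consists of the words with a leading or
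exceptional code, once each.

\paragraph{Live words.} If $p$ is empty, or begins with $1$ and ends with $0$, all words of $K(p)$ have the same code.
These sets $K(p)$ partition the words of length $n$ that begin with $1$ and end with $0$, since $p$ is what remains
when the last block is deleted. Apart from $\varnothing$ and $10$, each such $p$ is uniquely of the form $r00$ or
$r10$, where $r$ begins with $1$ and $1\le|r|\le n-4$. Call such a word $r$ \emph{live} if the code of $K(r00)$ is
leading. We need two facts.
\begin{enumerate}
\item[(L1)] \emph{The word $r$ is live if and only if the code of $K(r10)$ is leading.} If $r$ ends in $1$, then
$K(r00)$ and $K(r10)$ have the same code. If $r$ ends in $0$, this is Lemma~\ref{lem:leading}(b).
\item[(L2)] \emph{If $r\varepsilon$ is live, where $r$ is nonempty and $\varepsilon\in\{0,1\}$, then $r$ is live.} The
last block of $r\varepsilon00$ has length at least $3$, so by Lemma~\ref{lem:leading}(c) the code of
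$K(r\varepsilon0)$ is leading. Now use (L1).
\end{enumerate}

\paragraph{The leading codes.} Begin with the starting sector. Go through the live words $r$ in order of length, and
for each one push the ladder $L(r\st)$. This ladder is present when it is needed: $L(1\st)$ lies in the starting
sector, and if $r\varepsilon$ is live then, by (L2) and Lemma~\ref{lem:push}, $L(r\varepsilon\st)$ was created when
$L(r\st)$ was pushed. The ladders waiting to be pushed are face-disjoint at all times, so no push disturbs another.

The push for $r$ adds $K(r00)\cup K(r10)$ to the inventory. By Lemma~\ref{lem:leading}(a) and (L1), the final
inventory consists of the words with a leading code, once each. The push for $r$ also creates a third ladder,
$L(r\st0)$, which has not been touched.

\paragraph{The exceptional codes.} The words with an exceptional code $(\alpha,3,2,2)$ come in pairs
\[
w\,1\st0\,10\,10,
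\]
one pair for each word $w$ with block code $\alpha$ (the empty word if $\alpha$ is empty). Put $r=w1$, of length
$n-6$. The code of $K(r00)$ is $(\alpha,3,4)$, so $r$ is live by Lemma~\ref{lem:leading}(d). Hence the sector contains
the untouched ladder $L(r\st0)$, and with it $L(r\st01)$. Pushing $L(r\st01)$ adds exactly the two words $r\st01010$,
which are the required pair. Different pairs have different words $r$, so they use face-disjoint ladders. After these
pushes the inventory is as required, and Theorem~\ref{thm:main} is proved.\qed

\paragraph{Examples.} These are not needed for the proof. For $n=5$ the starting sector is already complete. For $n=7$
the only live word is $1$ and the exceptional code is $(3,2,2)$, giving $10+6+2=18=(2^7-2)/7$ words. For $n=11$ the
live words are those of Table~\ref{tab:eleven} and the exceptional code is $(2,2,3,2,2)$, giving
$18+166+2=186=(2^{11}-2)/11$ words.

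\begin{table}[ht]
\centering\small
\begin{tabular}{llr}
\toprule
live words $r$ & codes of $K(r00)$ and $K(r10)$ & words added\\
\midrule
$1$ & $(3,8)$ & 14\\
$1\st$ & $(4,7)$, $(2,2,7)$ & 24\\
$1\st\st$ & $(5,6)$, $(2,3,6)$, $(3,2,6)$ & 40\\
$101\st$, $1\st01$ & $(2,4,5)$, $(2,2,2,5)$, $(3,3,5)$ & 32\\
$101\st\st$, $1\st01\st$ & $(2,5,4)$, $(2,3,2,4)$, $(2,2,3,4)$, $(3,4,4)$, $(3,2,2,4)$ & 48\\
$101\st01$ & $(2,3,3,3)$ & 8\\
\bottomrule
\end{tabular}
\caption{The 21 live words for $n=11$, with a star standing for either letter. Each adds $2(n-|r|-3)$ words.}
\label{tab:eleven}
\end{table}

\section{Properties}
The \emph{rank} of a region is the number of curves that contain it. A diagram is \emph{monotone} if every region of
rank strictly between $0$ and $n$ borders a region of rank one lower and a region of rank one higher. The diagrams
built here are monotone. In the starting sector every vertex other than the poles has a lower and a higher neighbour.
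A push deletes only the interior edges of a ladder, and the ends of those edges keep a lower and a higher neighbour
along the sides of the strip. Each new vertex is an interior vertex of a rising path
\[
u[\varepsilon]\,0\,0^m,\quad u[\varepsilon]\,0\,10^{m-1},\quad\dots,\quad u[\varepsilon]\,0\,1^{m-1}0,\quad
u[\varepsilon]\,1\,1^{m-1}0
\]
in the new disk, so it too has both neighbours. The diagrams of \cite{Dzo26} are not monotone, so ours are different
from them. By the theorem of Bultena, Gr\"unbaum and Ruskey \cite{BGR99} that every monotone Venn diagram is
isomorphic to one with convex curves, ours can also be drawn with convex curves. We make no claim about the symmetry
of that drawing.

\section*{Tool and computational resource disclosure}
The construction and this note are the work of an AI system, Claude (Anthropic). No program was run, either to find
the construction or to check it, and the proof has not been formalized.

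\end{document}
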